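\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\fl}{fl}

\begin{document}

\title[Minimal Surfaces Without Ellipticity]{Regularity of anisotropic minimal surfaces with degenerate and singular integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in every dimension that flat almost minimizers of an anisotropic perimeter are Lipschitz graphs, for integrands that need not be elliptic or differentiable. A very weak modulus of convexity at large slopes is enough. When this modulus holds at all slopes we deduce partial regularity, and also $C^1$ regularity in $\R^3$ if the integrand is $C^{1,1}$.
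\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the surface energy
$$P(E;U)=\int_{U\cap\partial^*E}\Phi(\nu)\,d\HH^{n-1}$$
of a set $E\subset\R^n$, $n\geq2$, with locally finite perimeter and outer unit normal $\nu$. The integrand $\Phi$ is convex and positively one-homogeneous, and
$$\lambda|\xi|\leq\Phi(\xi)\leq\Lambda|\xi|$$
for some $0<\lambda\leq\Lambda$. It need not be even or differentiable. We allow the usual error in minimality:

\begin{defn}
Let $\kappa\geq0$ and $\alpha\in(0,1]$. We call $E$ a $(\kappa,\alpha)$-minimizer, or an almost minimizer, in an open set $\Omega$ if
$$P(E;B_r(x))\leq P(F;B_r(x))+\kappa r^{n-1+\alpha}$$
whenever $E\Delta F\subset\subset B_r(x)\subset\Omega$. If $\kappa=0$ we call $E$ a minimizer.
\end{defn}

The model example is a set minimizing $P(E)+\int_Eg$ with an unbounded forcing term $g\in L^q$, $q>n$. In this case $\alpha=1-n/q$.

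When $\Phi$ is smooth and uniformly elliptic, a sufficiently flat almost minimizer is a $C^1$ graph. This goes back to De Giorgi \cite{DG}, Almgren \cite{A} and Bombieri \cite{B}. Schoen, Simon and Almgren \cite{SSA} showed that the singular set of a minimizer has zero $\HH^{n-3}$ measure, and Figalli \cite{F} extended the theory to uniformly elliptic integrands of class $C^{1,1}$. These results rest on the regularity of solutions to a uniformly elliptic equation.

For functions, a good deal of ellipticity can be given up. Imbert and Silvestre \cite{IS} proved a Harnack inequality for equations that are uniformly elliptic only at large gradients, and Mooney \cite{M1} allowed in addition a drift in $L^n$. Savin's flatness theorem \cite{S} needs ellipticity only near the reference solution. Gradient regularity for degenerate convex functionals is studied in \cite{DSS}, \cite{CF}, \cite{M2} and \cite{LL}. Each of these works uses an ellipticity bound on some open set of gradients.

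Two results that use no such bound are closest to ours. Lamy and Tione \cite{LT} recently showed that a flat Lipschitz solution of a strictly monotone equation in two variables has nearly constant gradient. Ambrosio, Novaga and Paolini \cite{ANP} developed a regularity theory for sets in the plane and arbitrary $\Phi$. Both arguments are two-dimensional. For sets in dimension $n\geq3$ we know of no flatness theorem for strictly convex integrands that are not elliptic. Even for the $\ell^p$ norms with $p\in(1,\infty)\setminus\{2\}$, it seems to have been unknown whether a minimizer is a graph near almost every point of its boundary.

We show here that ellipticity can be replaced by a very weak form of strict convexity. In the spirit of \cite{IS} and \cite{M1}, we impose it only where the slope is large. Write $\angle(\cdot,\cdot)\in[0,\pi]$ for the angle between two vectors. For $\gamma\in[0,\pi/2)$ let
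$$\omega_\gamma(\delta)=\min\big\{\Phi(\nu)+\Phi(\nu')-\Phi(\nu+\nu')\big\},$$
where the minimum is over unit vectors with $\angle(\nu,\nu')\geq\delta$ and $\angle(\nu,e_n)\geq\gamma$.

\begin{defn}
We say that $\Phi$ satisfies $(C_\gamma)$ if $\omega_\gamma>0$ on $(0,\pi]$ and
$$\int_0^1\log\log\left(e+\frac1{\omega_\gamma(\delta)}\right)d\delta<\infty.$$
\end{defn}

Condition $(C_0)$ is invariant under rotations, and it allows a modulus as bad as $\exp(-\exp(\delta^{-1/2}))$. It holds with a power of $\delta$ in the following cases:
\begin{enumerate}
\item the $\ell^p$ norms, $1<p<\infty$;
\item any integrand that is real analytic away from the origin, by the {\L}ojasiewicz inequality;
\item any integrand plus a positive multiple of $|\xi|$, such as the energy of a faceted crystal with rounded edges.
\end{enumerate}
For $0<\gamma_0<\pi/2$ the integrand $\max\{|\xi|,\xi_n/\cos\gamma_0\}$ satisfies $(C_\gamma)$ when $\gamma>\gamma_0$. It corresponds to a minimal surface equation that holds only where $|\nabla u|>\tan\gamma_0$.

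Our main result is a flatness theorem:

\begin{thm}\label{Main}
Let $0\leq\gamma<\gamma'<\pi/2$ and assume $(C_\gamma)$. There is $\epsilon>0$, depending only on $n,\lambda,\Lambda,\alpha,\gamma,\gamma'$ and $\omega_\gamma$, with the following property. If $E$ is an $(\epsilon,\alpha)$-minimizer in $B_1$ and
$$|(E\Delta\{x_n<0\})\cap B_1|\leq\epsilon,$$
then $E$ agrees almost everywhere in $B_{1/2}$ with a subgraph $\{x_n<u(x')\}$, where $u$ has Lipschitz constant at most $\tan\gamma'$.
\end{thm}

Call $x\in\partial E$ \emph{regular} if there is a direction $\nu(x)$ such that, for every $\tau>0$, the set $E$ agrees in some ball centered at $x$ with a $\tau$-Lipschitz subgraph in that direction. Thus $\partial E$ is a Lipschitz hypersurface in a whole neighborhood of a regular point, and its normal is continuous at that point. Let $\Sigma$ be the set of points of $\partial E\cap\Omega$ that are not regular.

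\begin{thm}\label{Partial}
Let $n\geq3$, assume $(C_0)$, and let $E$ be an almost minimizer in $\Omega$. Then $\Sigma$ has Hausdorff dimension at most $n-2$. If $\Phi$ is $C^{1,\beta}$ away from the origin for some $\beta\in(0,1]$, then
$$\HH^{n-2-\beta}(\Sigma)=0.$$
\end{thm}

For $\beta=1$ this is the estimate of \cite{SSA}, now without ellipticity. In three dimensions it leaves no singular points:

\begin{thm}\label{ThreeD}
Let $n=3$, and assume that $\Phi$ satisfies $(C_0)$ and is $C^{1,1}$ away from the origin. Then almost minimizers have $C^1$ boundary. Moreover, a minimizer in $\R^3$ with nonempty boundary is a half-space.
\end{thm}

This applies to the $\ell^p$ norms with $2\leq p<\infty$ and to all real analytic integrands.

The main difficulty is that there is no useful linearized equation, so we cannot improve flatness. Instead we follow the area of the part of $\partial E$ where the normal is tilted by more than a given angle. Pushing the mass of $E$ down along parallel oblique lines removes all overhangs in that direction, and lowers the energy by an amount that controls the area of the steep ones. The lines without overhangs are left untouched, so the cost of localizing this operation is \emph{superlinear} in the tilted area (see Proposition \ref{MeasureEst}). The tilted area therefore decays doubly exponentially as the angle increases, which is fast enough to beat a very poor modulus of convexity.

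Several ingredients are classical. The rearrangement is a one-sided form of Steiner symmetrization, and it lowers the energy for the usual reason, namely Jensen's inequality (see for example \cite{CCF}). The iteration is of De Giorgi type, and the integral in $(C_\gamma)$ is familiar from Levinson's log-log theorem (see \cite{Do}). To estimate $\Sigma$ we intersect $E$ with its translates, a device taken from Savin and Valdinoci \cite{SV} and from Cinti, Serra and Valdinoci \cite{CSV}, and we finish with Federer's blow-up argument. For Lipschitz solutions of strictly monotone equations, a codimension one bound on the points where the gradient does not have vanishing mean oscillation is proved in \cite{LT}.

\begin{rem}
Some strict convexity is necessary. In Section 6 we give a minimizer for the $\ell^1$ norm in $\R^3$ that fails to be a Lipschitz graph on a set of positive area. We do not know whether $(C_0)$ can be weakened to strict convexity alone, or whether the $C^{1,1}$ hypothesis in Theorem \ref{ThreeD} can be dropped.
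\end{rem}

\begin{rem}
The $L^n$ norm of the forcing term $g$ is invariant under scaling, like that of the drift in \cite{M1}. Here the critical case has to be excluded: already for Euclidean length in the plane, $g\in L^2$ allows spiral points \cite{GMT}.
\end{rem}

\begin{rem}
The points near which $\partial E$ is not a Lipschitz graph form a relatively closed subset of $\Omega$ contained in $\Sigma$. We do not claim that $\Sigma$ itself is closed. Theorem \ref{ThreeD} fails in $\R^4$, even for smooth elliptic integrands, by an example of Morgan \cite{Mo}.
\end{rem}

Section 2 contains notation and standard facts about almost minimizers. In Section 3 we prove the measure estimate for the tilted part of the boundary, and in Section 4 we iterate it to obtain Theorem \ref{Main}. In Section 5 we bound the set of points that are not flat at any scale, and we prove Theorems \ref{Partial} and \ref{ThreeD}. Section 6 contains the crystalline example.

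\section{Preliminaries}

This section fixes notation and collects the density and compactness properties that we need. We use the basic theory of sets of finite perimeter from \cite{AFP} and \cite{Ma}. This includes slicing, the lower semicontinuity of $P$, and the inequality
\begin{equation}\label{Submodular}
P(A\cap A';U)+P(A\cup A';U)\leq P(A;U)+P(A';U).
\end{equation}
Unless we say otherwise, $c$ and $C$ denote positive constants depending only on $n,\lambda,\Lambda$. We call such constants universal.

\begin{defn}
We write $\cl(E)$ for the closed set of points $x$ such that $|E\cap B_r(x)|>0$ for all $r>0$, and we set $\partial E=\cl(E)\cap\cl(E^c)$. We let $\mu$ be the restriction of $\HH^{n-1}$ to $\partial^*E$, so that $D\chi_E=-\nu\mu$. The \emph{tilted area} of $E$ in $U$ is
$$m_\theta(U)=\mu\big(U\cap\{\angle(\nu,e_n)>\theta\}\big).$$
\end{defn}

\begin{defn}
The \emph{deficit} of a set $A$ in a ball $B$ is
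$$\Def(A;B)=P(A;B)-\inf\{P(F;B):\ F\Delta A\subset\subset B\}.$$
\end{defn}

Replacing $E$ by another set $G$ inside $U\subset\subset B$ gives
\begin{equation}\label{Paste}
P(E;U)\leq P(G;U)+\Lambda\,\HH^{n-1}\big((E\Delta G)\cap\partial U\big)+\Def(E;B).
\end{equation}
This holds for almost every $U$ in a family of concentric balls. It also holds for almost every $U$ in a family of coaxial cylinders of fixed height, provided that $\chi_E$ and $\chi_G$ equal the same constant near each end. See \cite[Chapter 16]{Ma}.

If $\nu'$ is a unit vector and $z\in\partial\Phi(\nu')$, then $z\cdot\xi\leq\Phi(\xi)$ for all $\xi$, with equality at $\xi=\nu'$. Hence $|z|\leq\Lambda$, and taking $\xi=\nu+\nu'$ we get
\begin{equation}\label{Bregman}
\Phi(\nu)-z\cdot\nu\geq\Phi(\nu)+\Phi(\nu')-\Phi(\nu+\nu')\geq0.
\end{equation}
The function $\omega_\gamma$ is continuous, nondecreasing and bounded by $2\Lambda$.

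\begin{rem}[{\bf Scaling}]\label{Scaling}
If $E$ is a $(\kappa,\alpha)$-minimizer in $B_r(x)$, then $(E-x)/r$ is a $(\kappa r^\alpha,\alpha)$-minimizer in $B_1$. Its tilted area in $B_1$ is $r^{1-n}m_\theta(B_r(x))$.
\end{rem}

\begin{lem}\label{Density}
There is a universal $c_0>0$ such that the following holds. If $E$ is a $(c_0,\alpha)$-minimizer in $B_1$ and $B_r(x)\subset B_1$, then $\mu(B_r(x))\leq Cr^{n-1}$ and
$$|E\cap B_r(x)|\geq c_0r^n\ \text{ if }x\in\cl(E),\qquad|E^c\cap B_r(x)|\geq c_0r^n\ \text{ if }x\in\cl(E^c).$$
\end{lem}

\begin{proof}
Inequality (\ref{Paste}) with $G=\emptyset$ gives, for almost every $s<r$,
$$\lambda\mu(B_s(x))\leq\Lambda\HH^{n-1}(E\cap\partial B_s(x))+c_0r^{n-1}.$$
This proves the first claim. Let $v(r)=r^{-n}|E\cap B_r(x)|$, and choose $s\in(r/2,r)$ with $\HH^{n-1}(E\cap\partial B_s(x))\leq4v(r)r^{n-1}$. The isoperimetric inequality for $E\cap B_s(x)$ yields
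$$v(r/2)\leq C\,(v(r)+c_0)^{\frac n{n-1}}.$$
Fix a universal $c<|B_1|$ with $C(2c)^{n/(n-1)}\leq c$, and let $c_0=2^{-n}c$. If $v(r)\leq c$ then $v(2^{-k}r)\leq c$ for all $k$, so $E$ does not have density one at $x$.

If $|E\cap B_r(x)|<c_0r^n$, this reasoning applies in $B_{r/2}(y)$ for every $y\in B_{r/2}(x)$. Then $|E\cap B_{r/2}(x)|=0$, so $x\notin\cl(E)$. The complement is an almost minimizer for $\Phi(-\xi)$ and is treated in the same way.
\end{proof}

\begin{lem}\label{Compact}
Assume that $A_k\to A$ in $L^1(B_R)$, that $P(A_k;B_R)$ is bounded, and that $\Def(A_k;B_R)\to0$. Then $\Def(A;B_R)=0$.
\end{lem}

\begin{proof}
Let $G\Delta A\subset B_s$ with $s<R$. Along a subsequence, $\HH^{n-1}((A_k\Delta G)\cap\partial B_\rho)\to0$ for almost every $\rho\in(s,R)$. By (\ref{Paste}) and lower semicontinuity, $P(A;B_\rho)\leq P(G;B_\rho)$ for almost every such $\rho$, which proves the lemma.
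\end{proof}

It follows that a sequence of blow-ups of an almost minimizer, or a sequence of minimizers in $\R^n$, has a subsequence converging in $L^1_{loc}$ to a minimizer in $\R^n$. By Lemma \ref{Density}, limits of boundary points are boundary points of the limit set.

\section{Measure Estimate}

The key estimate says that a small increase in the angle reduces the tilted area to a higher power of itself. It holds for every integrand.

\begin{prop}[{\bf Measure Estimate}]\label{MeasureEst}
Let $E$ be a $(\kappa,\alpha)$-minimizer in $B_1$ with $\kappa\leq c_0$ and $0\in\partial E$. Let $\theta\geq\gamma$ and $\delta>0$ satisfy $\theta+4\delta\leq\pi/2$. Then
$$\omega_\gamma(\delta)\;m_{\theta+4\delta}(B_{\delta/16})\leq C_2\,\delta^{-n-2}\left(m_\theta(B_1)^{\frac n{n-1}}+\kappa\right)$$
for a universal constant $C_2$.
\end{prop}

We compare $E$ with its rearrangement $E^*$ along lines of direction $e$, where $e$ makes an angle at most $\pi/2-\theta-2\delta$ with $e_n$. Let $m=m_\theta(B_1)$. A line that is changed by the rearrangement has to cross the tilted part of $\partial E$, so these lines have measure at most $m$. On each of them the change is confined to a segment whose length is of order $m^{1/(n-1)}$. The product of these two bounds controls the cost of joining $E^*$ to $E$.

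We begin with the bound on the length of the segments.

\begin{lem}\label{ConeLem}
Let $E$ be a $(c_0,\alpha)$-minimizer in $B_1$, and let $\theta\geq0$ and $0<\delta\leq1$. Let $x\in\cl(E^c)$ and $\bar x\in\cl(E)$ be distinct points of $B_{1/2}$ with
$$\angle(\bar x-x,e_n)\leq\frac\pi2-\theta-\delta.$$
Then
$$|\bar x-x|^{n-1}\leq C_1\delta^{-n}m_\theta(B_1)$$
for a universal constant $C_1$.
\end{lem}

\begin{proof}
Let $\ell=|\bar x-x|$ and $s=\delta\ell/8$. By Lemma \ref{Density}, the sets
$$A=E^c\cap B_s(x),\qquad\bar A=E\cap B_s(\bar x)$$
have measure at least $c_0s^n$. The function $h\mapsto|A\cap(\bar A-h)|$ has integral $|A||\bar A|$ and vanishes outside $B_{2s}(\bar x-x)$. So for some $h$ in this ball,
$$|A\cap(\bar A-h)|\geq cs^n.$$
We have $|h|\leq2\ell$ and $\angle(h,e_n)\leq\pi/2-\theta$. In particular, $h\cdot\nu\geq0$ wherever $\angle(\nu,e_n)\leq\theta$. Integrating $D\chi_E$ along segments parallel to $h$, we find
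$$c\,\delta^n\ell^n\leq\int_{B_s(x)}\big(\chi_E(y+h)-\chi_E(y)\big)^+dy\leq\int_{B_1}(h\cdot\nu)^-\,d\mu\leq2\ell\,m_\theta(B_1).$$
Dividing by $\ell$ gives the result.
\end{proof}

Next we quantify the energy that the rearrangement saves. Given a unit vector $e$, write points as $y+te$ with $y\in e^\perp$, and let
$$B'_\rho=e^\perp\cap B_\rho,\qquad Z_\rho=\{y+te:\ y\in B'_\rho,\ |t|<1/3\}.$$

\begin{lem}\label{RearrangeLem}
Assume that, almost everywhere in $Z_\rho$, we have $\chi_E=1$ for $t<-1/4$ and $\chi_E=0$ for $t>1/4$. Define
$$u(y)=-\frac13+\int_{-1/3}^{1/3}\chi_E(y+te)\,dt,\qquad E^*=\{y+te:\ t<u(y)\}.$$
Then for $0<\delta\leq\pi/2$,
$$P(E;Z_\rho)-P(E^*;Z_\rho)\geq\omega_\gamma(\delta)\;\mu\left(Z_\rho\cap\left\{\angle(\nu,e)\geq\tfrac\pi2+\delta,\ \angle(\nu,e_n)\geq\gamma\right\}\right).$$
\end{lem}

The reason is that the normal of $E^*$ is an average of the normals of $E$ on the same line. Since $E^*$ has no overhangs, this average is far from the normal of any steep overhang of $E$.

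\begin{proof}
Let $\Pi$ be the orthogonal projection onto $e^\perp$, and let $N$ be the image under $\Pi$ of the vector measure $\nu\mu$ restricted to $Z_\rho$. Take $\zeta\in C_c^\infty(B'_\rho)$, and take $\psi\in C_c^\infty(-1/3,1/3)$ with $\psi=1$ near $[-1/4,1/4]$. Then
$$\int\zeta\,dN=\int_E\nabla\big(\zeta(y)\psi(t)\big)\,dx=\int u\nabla\zeta\,dy+e\int\zeta\,dy.$$
Thus $u\in BV(B'_\rho)$ and $N=-Du+e\,dy$. Since $N\cdot e\geq0$, we can write $N=\bar\nu|N|$ for a Borel unit vector field $\bar\nu$ that satisfies $\bar\nu\cdot e\geq0$ at every point of $B'_\rho$.

Let $\phi_s$ be a mollifier on $e^\perp$ supported in $B'_s$. By Jensen's inequality, the energy of the subgraph of $u*\phi_s$ over $B'_{\rho-s}$ is
$$\int_{B'_{\rho-s}}\Phi(N*\phi_s)\,dy\leq\int_{B'_\rho}\Phi(\bar\nu)\,d|N|.$$
Let $z(y)$ be the element of least norm in $\partial\Phi(\bar\nu(y))$, which is a Borel function of $y$. Sending $s\to0$ and using lower semicontinuity, we obtain
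$$P(E^*;Z_\rho)\leq\int_{B'_\rho}\Phi(\bar\nu)\,d|N|=\int_{B'_\rho}z\cdot dN=\int_{Z_\rho}(z\circ\Pi)\cdot\nu\,d\mu.$$
Hence
$$P(E;Z_\rho)-P(E^*;Z_\rho)\geq\int_{Z_\rho}\big(\Phi(\nu)-(z\circ\Pi)\cdot\nu\big)\,d\mu.$$
By (\ref{Bregman}) the integrand is nonnegative. On the set in the statement we have $\angle(\nu,\bar\nu\circ\Pi)\geq\delta$, so there the integrand is at least $\omega_\gamma(\delta)$.
\end{proof}

We can now combine the two lemmas.

\begin{proof}[{\bf Proof of Proposition \ref{MeasureEst}}]
Set
$$m=m_\theta(B_1),\qquad\ell=(C_1\delta^{-n}m)^{\frac1{n-1}}\leq C\delta^{-2}m^{\frac1{n-1}}.$$
If $\ell\geq1/4$ then $m^{n/(n-1)}\geq c\,\delta^{n+2}$, and the estimate follows from $\mu(B_1)\leq C$. So we assume that $\ell<1/4$. Let $R=\delta/8$, and fix a unit vector $e$ in the cap
$$\Gamma=\{|e|=1:\ \angle(e,e_n)\leq\pi/2-\theta-2\delta\}.$$
Note that $Z_R\subset\subset B_{1/2}$.

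\vspace{3mm}
{\bf Size of the Modification:}
A point of $Z_R$ with $t>1/4$ makes an angle at most $\delta$ with $e$, and its distance to $0\in\cl(E^c)$ exceeds $\ell$. By Lemma \ref{ConeLem} it does not belong to $\cl(E)$. Likewise, points of $Z_R$ with $t<-1/4$ do not belong to $\cl(E^c)$. We may therefore define $E^*$ in $Z_R$ as in Lemma \ref{RearrangeLem}. We claim that
\begin{equation}\label{VolumeBound}
|(E\Delta E^*)\cap Z_R|\leq\ell m.
\end{equation}

For $y\in B'_R$, with $t$ ranging over $(-1/3,1/3)$, let
$$t_-(y)=\inf\{t:\ y+te\in\cl(E^c)\},\qquad t_+(y)=\sup\{t:\ y+te\in\cl(E)\}.$$
Lemma \ref{ConeLem} gives $t_+-t_-\leq\ell$. For almost every $y$, the slice $t\mapsto\chi_E(y+te)$ equals $1$ for almost all $t<t_-$ and $0$ for almost all $t>t_+$. So the slice of $E\Delta E^*$ has length at most $\ell$.

Let $V(y)$ be the positive variation of the slice of $\chi_E$. Either $V(y)\geq1$, or $V(y)=0$ and the slices of $E$ and $E^*$ coincide. Finally, $e\cdot\nu\geq0$ wherever $\angle(\nu,e_n)\leq\theta$, so the slicing formula gives
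$$\int_{B'_R}V\,dy=\int_{Z_R}(e\cdot\nu)^-\,d\mu\leq m.$$
This proves (\ref{VolumeBound}).

\vspace{3mm}
{\bf Comparison:}
By (\ref{VolumeBound}) there is $\rho\in(R/2,R)$ for which (\ref{Paste}) holds with $U=Z_\rho$ and $G=E^*$, and for which
$$\HH^{n-1}\big((E\Delta E^*)\cap\partial Z_\rho\big)\leq4\ell m/R.$$
Since $B_{\delta/16}\subset Z_\rho$ and $\Def(E;B_1)\leq\kappa$, Lemma \ref{RearrangeLem} yields
\begin{equation}\label{OneDirection}
\omega_\gamma(\delta)\;\mu\left(B_{\delta/16}\cap\left\{\angle(\nu,e)\geq\tfrac\pi2+\delta,\ \angle(\nu,e_n)\geq\gamma\right\}\right)\leq C\delta^{-3}m^{\frac n{n-1}}+\kappa.
\end{equation}

\vspace{3mm}
{\bf Conclusion:}
Suppose that $\angle(\nu,e_n)>\theta+4\delta$. Starting at $e_n$, move away from $\nu$ along a great circle through both, until reaching either $-\nu$ or the edge of $\Gamma$. This gives a point of $\Gamma$ whose angle with $\nu$ is at least $\pi/2+2\delta$. Hence any $\delta$-net of $\Gamma$ contains a vector $e$ with $\angle(\nu,e)\geq\pi/2+\delta$. We finish by summing (\ref{OneDirection}) over a net with at most $C\delta^{1-n}$ elements.
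\end{proof}

\section{Flatness Theorem}

We now apply Proposition \ref{MeasureEst} along a rapidly decreasing sequence of scales. The outcome is that a small tilted area stays small at all lower scales, if we increase the angle by a fixed small amount.

\begin{lem}\label{IterationLem}
Assume $(C_\gamma)$, and let $\tau>0$ satisfy $\gamma+2\tau<\pi/2$. The following holds for all sufficiently small $\epsilon_0$, depending on $n,\lambda,\Lambda,\alpha,\tau$ and $\omega_\gamma$. If $E$ is an $(\epsilon_0^2,\alpha)$-minimizer in $B_1$ with $0\in\partial E$ and $m_{\gamma+\tau}(B_1)\leq\epsilon_0$, then
$$m_{\gamma+2\tau}(B_r)\leq\epsilon_0^{1/2}\,r^{n-1}\quad\text{for all }r\leq1.$$
\end{lem}

At each step we use half of the gain in the exponent to pay for the change of scale and for the factor $\omega_\gamma$. Condition $(C_\gamma)$ makes the resulting increments of the angle summable.

\begin{proof}
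Let $w(\delta)=c\,\delta^{n+2}\omega_\gamma(\delta)$ for $\delta\in(0,1]$. Here $c\leq1/(2C_2)$ is universal and so small that $w(\delta)\leq\delta/16$. The function $w$ is continuous and strictly increasing, and it tends to $0$ at $0$. Put
$$b=\frac1{2n(n-1)},\qquad\sigma=\frac{\alpha b}2.$$
We take $\epsilon_0$ so small that $\epsilon_0^b\leq w(1)$ and $\epsilon_0^2\leq c_0$. Starting from $r_0=1$ and $\theta_0=\gamma+\tau$, define
$$\epsilon_{k+1}=\epsilon_k^{1+\sigma},\qquad r_{k+1}=\epsilon_k^b\,r_k,\qquad\delta_k=w^{-1}(\epsilon_k^b),\qquad\theta_{k+1}=\theta_k+4\delta_k.$$

\vspace{3mm}
{\bf The Angles:}
Since $\epsilon_0^b\leq1/16$, we have $\epsilon_k^b\leq\exp(-(1+\sigma)^k)$. So $\delta_k>t$ implies $(1+\sigma)^k<\log(1/w(t))$. It follows that
$$\sum_{k\geq0}\delta_k=\int_0^{\delta_0}\#\{k:\ \delta_k>t\}\,dt\leq\int_0^{\delta_0}\left(1+\frac{\log\log(1/w(t))}{\log(1+\sigma)}\right)dt.$$
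The last integrand is integrable near $0$ by $(C_\gamma)$, and $\delta_0\to0$ as $\epsilon_0\to0$. Hence $\theta_k\leq\gamma+2\tau$ for all $k$ if $\epsilon_0$ is small.

\vspace{3mm}
{\bf Inductive Step:}
Let $\kappa_k=\epsilon_0^2r_k^\alpha$. Since $\alpha b=2\sigma$, we have $\kappa_k=\epsilon_k^2\leq\epsilon_k^{n/(n-1)}$. We claim that
\begin{equation}\label{Decay}
r_k^{1-n}m_{\theta_k}(B_{r_k})\leq\epsilon_k\quad\text{for all }k.
\end{equation}
This holds for $k=0$. Assume it for some $k$. We have $r_{k+1}=w(\delta_k)r_k\leq\delta_kr_k/16$, so Proposition \ref{MeasureEst}, rescaled to $B_{r_k}$, gives
$$r_k^{1-n}m_{\theta_{k+1}}(B_{r_{k+1}})\leq\frac{\epsilon_k^{n/(n-1)}+\kappa_k}{2w(\delta_k)}\leq\epsilon_k^{\frac n{n-1}-b}.$$
Multiplying by $(r_k/r_{k+1})^{n-1}=\epsilon_k^{-b(n-1)}$, we get
$$r_{k+1}^{1-n}m_{\theta_{k+1}}(B_{r_{k+1}})\leq\epsilon_k^{1+\frac1{2(n-1)}}\leq\epsilon_{k+1}.$$

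\vspace{3mm}
{\bf Conclusion:}
If $r_{k+1}<r\leq r_k$, then (\ref{Decay}) gives
$$r^{1-n}m_{\gamma+2\tau}(B_r)\leq\epsilon_k^{1-b(n-1)}\leq\epsilon_0^{1/2},$$
as required.
\end{proof}

To prove the main theorem, we check that flatness makes the tilted area small. Lemmas \ref{IterationLem} and \ref{ConeLem} then rule out steep chords of $\partial E$.

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Let $\tau=(\gamma'-\gamma)/3$. Fix $\epsilon_0$ as in Lemma \ref{IterationLem}, and so small that
\begin{equation}\label{EpsChoice}
C_1\tau^{-n}\epsilon_0^{1/2}<3^{1-n}.
\end{equation}
We will take $\epsilon\leq\epsilon_0^2$ much smaller.

Let $H=\{x_n<0\}$ and $z\in\partial\Phi(e_n)$. Choose $\rho\in(7/8,1)$, admissible in (\ref{Paste}), with $\HH^{n-1}((E\Delta H)\cap\partial B_\rho)\leq16\epsilon$. By (\ref{Paste}) and the divergence theorem for the constant field $z$,
$$P(E;B_\rho)\leq\int_{B_\rho\cap\partial H}z\cdot e_n\,d\HH^{n-1}+C\epsilon\leq\int_{B_\rho}z\cdot\nu\,d\mu+C\epsilon.$$
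Together with (\ref{Bregman}) this gives $\omega_\gamma(\tau)\,m_{\gamma+\tau}(B_{7/8})\leq C\epsilon$. For $\epsilon$ small we may thus apply Lemma \ref{IterationLem} in $B_{1/8}(x)$, for any $x\in\partial E\cap B_{3/4}$. We obtain
\begin{equation}\label{AllScales}
m_{\gamma+2\tau}(B_r(x))\leq\epsilon_0^{1/2}r^{n-1}\quad\text{for all }r\leq1/8.
\end{equation}
By Lemma \ref{Density} we also have, with $d=C\epsilon^{1/n}$,
\begin{equation}\label{Slab}
\cl(E)\cap B_{3/4}\subset\{x_n<d\},\qquad\cl(E^c)\cap B_{3/4}\subset\{x_n>-d\}.
\end{equation}

Suppose that two distinct points $x,\bar x\in\partial E\cap B_{3/4}$ satisfy $\angle(\bar x-x,e_n)\leq\pi/2-\gamma'$. By (\ref{Slab}), $|\bar x-x|\sin\gamma'\leq2d$, so $r=3|\bar x-x|$ is at most $1/8$ for $\epsilon$ small. Apply Lemma \ref{ConeLem} in $B_r(x)$ with $\theta=\gamma+2\tau$ and $\delta=\tau$. In view of (\ref{AllScales}), the result contradicts (\ref{EpsChoice}). We conclude that
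$$|\bar x_n-x_n|\leq\tan\gamma'\,|\bar x'-x'|\quad\text{for all }x,\bar x\in\partial E\cap B_{3/4}.$$

For $|x'|\leq1/2$, the vertical segment in $B_{3/4}$ over $x'$ is covered by the closed sets $\cl(E)$ and $\cl(E^c)$. By (\ref{Slab}) it meets both, so it meets $\partial E$. By the last inequality it does so at a single height $u(x')$, and $u$ has Lipschitz constant at most $\tan\gamma'$. By connectedness, the part of the segment above $u(x')$ misses $\cl(E)$ and the part below misses $\cl(E^c)$. This proves the theorem.
\end{proof}

\section{Singular Set}

In this section $n\geq3$ and $(C_0)$ holds. We fix $\beta\in[0,1]$ and $M$ such that
\begin{equation}\label{Smoothness}
\Phi(\nu+\xi)+\Phi(\nu-\xi)-2\Phi(\nu)\leq M|\xi|^{1+\beta}\quad\text{for }|\nu|=1,\ |\xi|\leq1/2.
\end{equation}
This is always possible with $\beta=0$, and it is possible with $\beta>0$ when $\Phi$ is $C^{1,\beta}$ away from the origin.

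Write $H_\nu=\{x\cdot\nu<0\}$, and measure flatness by
$$\fl(E,x,r)=\min_{|\nu|=1}\ r^{-n}\big|\big(E\Delta(x+H_\nu)\big)\cap B_r(x)\big|.$$
This quantity is continuous in $x$, and continuous in $E$ with respect to $L^1_{loc}$ convergence. If its lower limit as $r\to0$ is zero, then some blow-up of $E$ at $x$ is a half-space. Theorem \ref{Main}, with $\gamma=0$ and $\gamma'$ arbitrarily small, then shows that $x$ is regular. The converse is clear. So for an almost minimizer,
\begin{equation}\label{SigmaFlat}
\Sigma=\Big\{x\in\partial E\cap\Omega:\ \liminf_{r\to0}\fl(E,x,r)>0\Big\}.
\end{equation}
By a blow-up argument it will be enough to study minimizers in $\R^n$ and the closed sets
$$S_\epsilon(E)=\{x\in\partial E:\ \fl(E,x,r)\geq\epsilon\text{ for all }r>0\}.$$

\begin{prop}\label{SingularEst}
Let $E$ be a minimizer in $\R^n$, let $\epsilon>0$, and let $K\subset S_\epsilon(E)$ be compact. Then $\HH^{n-2-\beta}(K)$ is finite, and it is zero if $\beta>0$.
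\end{prop}

The idea is to push $E$ a distance $r$ in two opposite directions and intersect the two sets. The total cost is of order $r^{1+\beta}$. Near each point of $K$ the intersection can be improved by an amount of order $r^{n-1}$, and this limits the number of such points. We first establish the improvement.

\begin{lem}\label{GainLem}
For each $\epsilon>0$ there are vectors $h_1,\dots,h_J\in B_1$, depending on $\epsilon$ and $\Phi$, with the following property. If $E$ is a minimizer in $\R^n$ and $0\in S_\epsilon(E)$, then for some $j$,
$$\Def\big((E+h_j)\cap(E-h_j);B_2\big)\geq1/J.$$
\end{lem}

\begin{proof}
Let $\{h_j\}$ be a dense sequence in $B_1$, and suppose that for every $J$ there is a counterexample $E_J$. A subsequence converges to a minimizer $E$ with $0\in S_\epsilon(E)$. By Lemma \ref{Compact}, the set
$$E^h=(E+h)\cap(E-h)$$
is a minimizer in $B_2$ for each $h=h_j$. By the same lemma, this is then true for all $h\in B_1$.

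Take $x,\bar x\in\partial^*E\cap B_1$ with normals $\nu,\nu'$, and let $h=(\bar x-x)/2$. The blow-up of $E^h$ at $(x+\bar x)/2$ is $H_\nu\cap H_{\nu'}$, which must therefore be a minimizer.

If $\nu'\neq\pm\nu$, this set is the product of a convex planar sector with $\R^{n-2}$. Remove from it the prism $T\times[0,L]^{n-2}$, where $T$ is the triangle with two sides of unit length along the edges of the sector. The energy changes by at most
$$-\big(\Phi(\nu)+\Phi(\nu')-\Phi(\nu+\nu')\big)L^{n-2}+CL^{n-3},$$
which is negative for large $L$. Hence $\nu'=\pm\nu$.

Thus $\chi_E$ is a function of one variable in $B_1$. It has finitely many jumps in $B_{1/2}$, and one of them passes through the origin. So $\fl(E,0,r)=0$ for small $r$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{SingularEst}}]
Let $s=n-2-\beta\geq0$. In this proof $C$ may also depend on $\epsilon$, $\Phi$ and $M$.

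\vspace{3mm}
{\bf First Step:}
We claim that if $\eta\in C_c^\infty(\R^n)$ equals $1$ in a neighborhood of $K$, then
\begin{equation}\label{CapacityBound}
\HH^s(K)\leq C\int|\nabla\eta|^{1+\beta}\,d\mu.
\end{equation}
For small $r$, take a maximal family of disjoint balls $B_{2r}(x_i)$, $1\leq i\leq I$, centered on $K$. The balls $B_{4r}(x_i)$ cover $K$. By Lemma \ref{GainLem} there is a single $h\in B_1$ such that
\begin{equation}\label{LocalGain}
\Def\big((E+rh)\cap(E-rh);B_{2r}(x_i)\big)\geq r^{n-1}/J
\end{equation}
for at least $I/J$ indices $i$.

For small $r$ the maps $T_\pm(x)=x\pm r\eta(x)h$ are diffeomorphisms. The sets $E_\pm=T_\pm(E)$ agree with $E\pm rh$ in each $B_{2r}(x_i)$, and they agree with $E$ outside the support of $\eta$. A direct computation gives the exact formula
$$(\operatorname{cof}DT_\pm)\nu=\nu\pm r\big((h\cdot\nabla\eta)\nu-(h\cdot\nu)\nabla\eta\big).$$
Let $B$ be a ball that contains the support of $\eta$. By (\ref{Submodular}), the change of variables formula and (\ref{Smoothness}),
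\begin{align*}
P(E_+\cap E_-;B)+P(E_+\cup E_-;B)&\leq P(E_+;B)+P(E_-;B)\\
&\leq2P(E;B)+Cr^{1+\beta}\int|\nabla\eta|^{1+\beta}\,d\mu.
\end{align*}

Both sets on the left are competitors for $E$, so $P(E_+\cup E_-;B)\geq P(E;B)$. The intersection remains a competitor after we improve it in each of the disjoint balls where (\ref{LocalGain}) holds. Therefore
$$P(E_+\cap E_-;B)\geq P(E;B)+Ir^{n-1}/J^2.$$
We conclude that $Ir^s\leq C\int|\nabla\eta|^{1+\beta}d\mu$. Letting $r\to0$ gives (\ref{CapacityBound}). In particular $\HH^s(K)<\infty$.

\vspace{3mm}
{\bf Second Step:}
Assume that $\beta>0$. We use the standard argument that a set of finite measure in the critical dimension has zero capacity.

Let $U$ be any neighborhood of $K$. Cover $K$ by finitely many balls $B_{\rho_i}(y_i)$ with $B_{4\rho_i}(y_i)\subset U$ and $\sum\rho_i^s\leq C(\HH^s(K)+1)$. Mollify the function
$$\max_i\ \min\big\{1,\,(3-|x-y_i|/\rho_i)^+\big\}$$
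at a scale smaller than every $\rho_i$. The result $\eta_U\in C_c^\infty(U)$ equals $1$ near $K$. By Lemma \ref{Density},
$$\int|\nabla\eta_U|^{1+\beta}\,d\mu\leq\sum_i\rho_i^{-1-\beta}\mu(B_{4\rho_i}(y_i))\leq C(\HH^s(K)+1).$$

Now choose neighborhoods $U_1,U_2,\dots$ of $K$ with $\eta_{U_j}=1$ on $U_{j+1}$. At each point, at most one of the gradients $\nabla\eta_{U_j}$ is nonzero. Applying (\ref{CapacityBound}) to the average of the first $k$ of these functions, we get
$$\HH^s(K)\leq Ck^{-\beta}(\HH^s(K)+1).$$
Letting $k\to\infty$ completes the proof.
\end{proof}

The two remaining theorems now follow by compactness.

\begin{proof}[{\bf Proof of Theorem \ref{Partial}}]
Let $s=n-2-\beta$ if $\beta>0$, and let $s>n-2$ be arbitrary if $\beta=0$. We must show that $\HH^s(\Sigma)=0$. By (\ref{SigmaFlat}), $\Sigma$ is the union of the closed sets
$$\Sigma_j=\big\{x\in\partial E:\ B_{1/j}(x)\subset\Omega,\ \fl(E,x,r)\geq1/j\text{ for all }r\leq1/j\big\}.$$
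Suppose that $\HH^s(\Sigma_j)>0$. By the density theorem for the Hausdorff content $\HH^s_\infty$ (see \cite[Chapter 11]{G}), there are $x\in\Sigma_j$, $a>0$ and $r_k\to0$ such that the compact sets
$$K_k=\overline{B_1}\cap r_k^{-1}(\Sigma_j-x)$$
satisfy $\HH^s_\infty(K_k)\geq a$. When $s=0$ any $x\in\Sigma_j$ will do.

Along a subsequence, $(E-x)/r_k$ converges to a minimizer $E_\infty$ in $\R^n$, and $K_k$ converges in the Hausdorff distance to a compact set $K$. By the continuity of $\fl$ we have $K\subset S_{1/j}(E_\infty)$. Every open cover of $K$ covers $K_k$ for large $k$, so $\HH^s_\infty(K)\geq a$. This contradicts Proposition \ref{SingularEst}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{ThreeD}}]
Theorem \ref{Partial} with $n=3$ and $\beta=1$ gives $\HH^0(\Sigma)=0$. So every boundary point is regular, and $\partial E$ is $C^1$.

Now let $E$ be a minimizer in $\R^3$ with $0\in\partial E$. As $k\to\infty$, a subsequence of $E/k$ converges to a minimizer $E_\infty$ with $0\in\partial E_\infty$. By the first part, the blow-up of $E_\infty$ at $0$ is a half-space $H_\nu$. A diagonal argument gives $R_j\to\infty$ with $E/R_j\to H_\nu$ in $L^1(B_1)$. By Theorem \ref{Main}, $E$ is a subgraph in the direction $\nu$ in $B_{R_j/2}$, with Lipschitz constant tending to $0$. Hence $E=H_\nu$.
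\end{proof}

\section{A Crystalline Example}

We end by showing that Theorems \ref{Main} and \ref{Partial} fail for $\Phi(\xi)=|\xi_1|+|\xi_2|+|\xi_3|$. For related results and examples concerning Lipschitz regularity with crystalline energies, see Novaga and Paolini \cite{NP}.

Let $K\subset\R$ be a Cantor set of positive measure that contains $0$. Let $a$ be a $\frac12$-Lipschitz function that vanishes on $K$ and takes both signs in each bounded component of $\R\setminus K$. Let $\varphi:\R\to[0,1]$ be increasing, with a dense set of jumps. Define
$$E=\{x_1+x_2<a(x_1-x_2)\,\varphi(x_3)\}.$$
The function $\chi_E$ is monotone on every line parallel to a coordinate axis. In a cube with edges parallel to the axes, the energy of a set is the sum over the three directions of the integrated variations of its slices. A monotone slice has the least variation for its end values. Hence $E$ has locally finite perimeter and is a minimizer in $\R^3$.

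At each jump of $\varphi$, the boundary contains horizontal faces. Their outer normal is $-e_3$ where $a>0$ and $e_3$ where $a<0$. Faces of both kinds occur in every neighborhood of every point of
$$\{x_1+x_2=0,\ x_1-x_2\in K\},$$
which is a subset of $\partial E$ with positive $\HH^2$ measure. The normals of a Lipschitz subgraph lie in an open hemisphere. So near these points $E$ is not a Lipschitz subgraph in any direction. Multiplying $a$ by a small constant makes $E$ as flat as we like in $B_1$.

\end{document}
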